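\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unforced SQG]{Non-unique solutions of unforced SQG for almost every initial datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is $s_0<1$ such that, for $s_0<s<2$, almost every datum in $H^s(\R^2)$, in the sense of prevalence, has a continuum of weak solutions of the unforced inviscid surface quasi-geostrophic (SQG) equation. The exponent $2$ is sharp. The solutions are vanishing viscosity limits, they are bounded when the datum is, and they separate immediately. The cause is a point singularity which produces non-uniqueness and still does so after a rough perturbation with no symmetry.

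\bigskip

CLASSIFICATION CODE: 35Q35, 35Q86, 35A02.
\end{abstract}

\maketitle

\section{Introduction}

The inviscid surface quasi-geostrophic equation (SQG) without forcing,
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=T[\theta]:=\nabla^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{\frac12},
\end{equation}
models the temperature on the boundary of a rotating stratified fluid \cite{CMT}. We study it on $\R^2\times[0,\infty)$. It is locally well-posed in $H^s$ for $s>2$. For rougher data, Resnick \cite{Res} constructed global weak solutions in $L^2$.

Convex integration has produced non-unique solutions of increasing regularity. Buckmaster, Shkoller and Vicol \cite{BSV} gave the first examples, and Cheng, Kwon and Li \cite{CKL} found stationary ones. Dai and Peng \cite{DP} and Bulut, Huynh and Palasek \cite{BHP} gained regularity by allowing a force. Without force, Dai, Giri and Radu \cite{DGR} and Isett and Looi \cite{IL} reached every negative H\"older exponent. Bru\`e, Jin and Nguyen \cite{BJN} reached $L^p$ for some $p>\frac43$, and Dai \cite{Dai} for every $p<3$. These schemes do not reach $L^3$, where the Hamiltonian is conserved \cite{IV}.

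A second approach uses instability. Following Vishik \cite{Vis}, Castro, Faraco, Mengual and Solera \cite{CFMS} proved non-uniqueness for SQG in supercritical Sobolev spaces, with a force designed for the purpose. For the two dimensional Euler equation, unforced examples were recently given by Coiculescu \cite{Coi}, Choi \cite{Choi}, and Hou, Qin, Song and Zhang \cite{HQSZ}. The datum in \cite{Coi} is a radial sum of nested unstable vortices, and the solutions have a three-fold symmetry.

Examples of this kind leave open whether non-uniqueness depends on exact tuning of the datum or the force. Some results suggest that it does. Uniqueness holds for Baire generic $L^2$ data for the two dimensional Euler equation (Galeati \cite{Gal}) and for the critically dissipative SQG (Yuzbasioglu \cite{Yuz}). We prove that for \eqref{sqg} non-uniqueness is stable, and that in the sense of measure it is the rule just below the well-posedness threshold.

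\subsection{Symmetric form of the nonlinear term}
We write $\ip fg=\int fg$, without conjugation. The kernel of $T$ is $K(x)=-x^\perp/(2\pi|x|^3)$. Since it is odd,
\begin{equation}\label{Q}
\begin{split}
Q(f,g;\zeta):=&\int (fT[g]+gT[f])\cdot\nabla\zeta\,dx\\
=&\iint K(x-y)\cdot(\nabla\zeta(x)-\nabla\zeta(y))f(x)g(y)\,dx\,dy.
\end{split}
\end{equation}
When $\nabla\zeta$ is unbounded, the second line is the definition. The $L^2$ bound for $T$ and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{Qb}
|Q|\le 2\|\nabla\zeta\|_\infty\|f\|_2\|g\|_2,\qquad |Q|\le C\|\nabla^2\zeta\|_\infty\|f\|_{4/3}\|g\|_{4/3}.
\end{equation}
We have $Q(f,g;\zeta)=0$ if $f$ and $g$ are radial. For $\zeta\in C_c^\infty$, the form $Q(\cdot,\cdot\,;\zeta)$ is compact on $L^2$. Indeed, the part $|x-y|<r$ of the kernel has norm $O(r)$, and the rest is Hilbert--Schmidt.

\subsection{Notion of weak solutions and main results}
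A weak solution of \eqref{sqg} with datum $\theta_0$ is a bounded, weakly continuous curve in $L^2$ such that
\[\ip{\theta(t)}\zeta=\ip{\theta_0}\zeta+\frac12\int_0^tQ(\theta,\theta;\zeta)\,ds,\qquad \zeta\in C_c^\infty(\R^2).\]
We work in a smaller class, defined through the viscous equation
\begin{equation}\label{visc}
\partial_t\theta+T[\theta]\cdot\nabla\theta=\nu\Delta\theta.
\end{equation}
This equation is globally well-posed in $L^2\cap L^4$, and the $L^p$ norms of its solutions do not increase; see \cite{Res,CW}.

\begin{Definition}
Let $\theta_0\in L^2\cap L^4$. A \emph{vanishing viscosity solution} is a limit of solutions of \eqref{visc} with viscosities $\nu_N\to0$ and data $\theta_0^N$ such that $\|\theta_0^N-\theta_0\|_{L^1\cap L^\infty}\to0$. The limit is taken weakly in $L^2$, locally uniformly in time. The datum $\theta_0$ is \emph{branching} if for every $\tau>0$ it has a continuum of vanishing viscosity solutions that are pairwise distinct on $[0,\tau]$.
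\end{Definition}

By compactness of $Q$, a vanishing viscosity solution is a weak solution. It satisfies $\|\theta(t)\|_p\le\|\theta_0\|_p$ for $1\le p\le\infty$.

A Borel subset $\mathcal N$ of a separable Banach space is \emph{prevalent} if there is a compactly supported probability measure giving full measure to every translate of $\mathcal N$ \cite{HSY}. Prevalent sets are dense and closed under countable intersections. In finite dimensions they are the sets of full Lebesgue measure.

\begin{Theorem}\label{thm1}
There is $s_0<1$ such that, for every $s_0<s<2$, the branching data contain a prevalent subset of $H^s(\R^2)$.
\end{Theorem}

In particular, for $1<s<2$ almost every datum in $H^s$ has a continuum of bounded weak solutions. For $s>2$ no datum is branching: an $L^2$ estimate of the difference shows that every vanishing viscosity solution agrees with the local classical one. Theorem \ref{thm1} follows from a criterion at a single point.

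\begin{Theorem}\label{thm2}
There is $\alpha_0\in(\frac12,1)$ with the following property. For $\alpha_0<\alpha<1$ and $\frac4{1-\alpha}<q<\infty$, there exist $\varepsilon>0$ and a radial, compactly supported $\Theta\in C^\alpha\cap\bigcap_{s<1+\alpha}H^s$ such that $\theta_0\in L^2\cap L^q$ is branching whenever
\begin{equation}\label{crit}
\limsup_{r\to0}\,r^{-\alpha-\frac2q}\,\|\theta_0-c-a\Theta(\cdot-x_0)\|_{L^q(B_r(x_0))}<\varepsilon|a|
\end{equation}
for some $x_0\in\R^2$, $c\in\R$ and $a\ne0$.
\end{Theorem}

Thus the branching data contain an open subset of $L^2\cap C^\alpha$ whose closure contains $C_c^\infty$. The numbers $\alpha_0$ and $s_0$ are close to $1$ and are not computed. The method does not give prevalence in $L^2$, and we claim no spatial continuity of the solutions for $t>0$.

The closest earlier work is \cite{Coi}. It contains, for the Euler equation, the nested vortices with growth rates in a ratio close to one, and the seed placed on the innermost vortex of a truncation. The picture of errors climbing through infinitely many scales in finite time goes back to Lorenz \cite{Lor}. The additional points here are the following. All perturbations are controlled in $L^2$, since SQG offers no global regularity theory and the background is rough. No symmetry is imposed. Finally, there is no stationary solution to compare with, and solutions are distinguished by a winding number.

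Section \ref{sec-outline} sets up the scheme. Section \ref{sec-proof} constructs the vortex, proves an iterative statement and deduces both theorems.

\section{An instability scheme for the unforced equation}\label{sec-outline}

The building block is a smooth radial function $V$, supported in $\overline B_1$ and constant near the origin (Lemma \ref{le-V}). Its linearization
\[\cL f=-T[V]\cdot\nabla f-T[f]\cdot\nabla V\]
has a dominant eigenvalue $\lambda$ with $\Re\lambda=1$, eigenfunction $g$ and dual eigenfunction $\chi$.

We choose positive parameters $h,\eta,\delta,\rho,\varepsilon$ in this order, each small in terms of $V$ and the previous ones; $\varepsilon$ also depends on $q$. In particular $V$ is constant on $B_{4h}$ and $\delta\le\frac1{10}$. A constant $C$ depends only on $V$, and subscripts indicate further dependence. A constant $C_\delta$ may depend on $h,\eta,\delta$, but not on $\rho$. Set
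\[\rho^\alpha=(1+\delta)\rho,\quad \omega=\rho^{3+2\alpha}=(1+\delta)^2\rho^5,\quad L=\log\frac1\rho,\quad \bar t=\frac{6L}\delta,\quad \mu=1-\frac\delta2.\]
With $\delta$ fixed, the small values of $\rho$ correspond to an interval $\alpha\in(\alpha_0,1)$. Define
\[\Theta=\sum_{n\ge0}\Theta_n,\qquad \Theta_n(x)=\rho^{n\alpha}V(\rho^{-n}x).\]
This function has the regularity stated in Theorem \ref{thm2}.

Let $\theta_0\in L^2\cap L^q$. For $N\in\mathbb N$ and a complex number $\sigma$ with $|\sigma|=1$, let $\theta^{N,\sigma}$ solve \eqref{visc} with viscosity $\rho^{3N}$ and datum
\begin{equation}\label{data}
\theta_0-\sum_{n>N}\Theta_n+2\omega\rho^{N\alpha}\Re\big(\sigma g(\rho^{-N}x)\big).
\end{equation}
The last term is the \emph{seed}. To examine level $n\le N$, we pass to
\[\theta(x,t)=\rho^{-n\alpha}\theta^{N,\sigma}\big(\rho^nx,(1+\delta)^{-n}t\big),\]
which solves \eqref{visc} with some $\nu\le\rho^N$. The vortex $\Theta_n$ becomes $V$, and the larger vortices become
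\[V^o=\sum_{j=1}^nV_j,\qquad V_j(x)=\rho^{-j\alpha}V(\rho^jx),\qquad \nabla V_j=s_j(\nabla V)(\rho^jx),\]
where $s_j=(1+\delta)^{-j}$. We put $V_0=V$.

We split $\theta$ using the linear operator $\partial_t+u\cdot\nabla-\nu\Delta$, with $u=T[\theta]$. The \emph{inner part} $\vartheta$ solves the homogeneous equation. Its datum consists of the rescaled $\Theta_{n+1},\dots,\Theta_N$ and the seed if $n<N$, and $\vartheta=0$ if $n=N$. Hence at all times
\begin{equation}\label{inner}
\|\vartheta\|_p\le C\rho^{1+\frac2p},\qquad 1\le p\le\infty.
\end{equation}
Fix $\psi_0\in C_c^\infty(B_1)$ with $\int\psi_0=1$. The \emph{background} $G$ and the \emph{center} $X$ solve
\begin{equation}\label{GX}
\begin{split}
(\partial_t+u\cdot\nabla-\nu\Delta)G&=-(T[G]-X')\cdot\nabla V^o(\cdot-X),\\
X'&=\ip{T[G]}{\psi_0(\cdot-X)},
\end{split}
\end{equation}
where $X(0)=0$ and $G(0)$ is the rescaled $\theta_0-\Theta$. The right hand sides are locally Lipschitz in $(G,X)\in L^2\times\R^2$ and bounded by $C_{n,\rho}\|G\|_2$. So \eqref{GX} has a unique global solution.

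From now on we use coordinates centered at $X(t)$. We write
\[\theta=V+V^o+G+\vartheta+W,\qquad T_0[G]=T[G]-\ip{T[G]}{\psi_0},\]
\[D=\partial_t+v\cdot\nabla-\nu\Delta,\qquad v=T[V+V^o]+T_0[G]+T[W+\vartheta].\]
The velocity of a radial function is tangent to circles. Therefore $D\vartheta=0$, $DG=-T_0[G]\cdot\nabla V^o$, and
\begin{equation}\label{W}
DW=-T[W+\vartheta]\cdot\nabla(V+V^o)-T_0[G]\cdot\nabla V+\nu\Delta(V+V^o).
\end{equation}
Here $W(0)=0$ if $n<N$, and $W(0)=2\omega\Re(\sigma g)$ if $n=N$. We also define $w$ by $D(V+w)=0$ and $w(0)=W(0)$, so that
\begin{equation}\label{w}
Dw=-(T[W+\vartheta]+T_0[G])\cdot\nabla V+\nu\Delta V.
\end{equation}
All these functions lie in $C_tL^2\cap L^2_tH^1$ locally in time. By the standard energy estimate, they and $X$ depend continuously on $\sigma$.

Consecutive levels are linked as follows. Let $\vartheta^+=V+w+\vartheta$, formed at level $n+1$. The inner part at level $n$ is
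\[\vartheta(x,t)=\rho^\alpha\vartheta^+\big(\rho^{-1}(x-y(t)),(1+\delta)t\big),\]
where $y(t)$ is the position of the center of level $n+1$. Consequently
\begin{equation}\label{link}
Q(\vartheta,\vartheta;\zeta)=\omega\,Q\big(\vartheta^+,\vartheta^+;\rho^{-2}\zeta(y+\rho\,\cdot)\big).
\end{equation}

The unstable amplitude at level $n$ is
\[z(t)=\ip{W+\vartheta}\chi.\]
We will see that $z'\approx\lambda z+\frac12Q(\vartheta,\vartheta;\chi)$. While level $n+1$ grows to amplitude $\eta$, the last term is nearly a multiple of $e^{\lambda(1+\delta)t}$. This is almost resonant, and it leaves in $z$ a signal of size $\omega\eta/\delta$ carrying the phase of level $n+1$. Afterwards we know little about the inner part. However, \eqref{Qb} and \eqref{inner} bound its effect by $C\omega$, which is smaller since $\delta\ll\eta$. Thus the phase $\sigma$ passes through all levels, in a total time that is bounded independently of $N$.

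\section{Proof of the main theorems}\label{sec-proof}

\subsection{Nonlocal operators and an auxiliary lemma}
The rescaled background is measured in norms that allow growth at infinity. Set
\[|f|_{p,\beta}=\sup_{r\ge1}r^{-\beta-\frac2p}\|f\|_{L^p(B_r)},\qquad \jx=(1+|x|^2)^{\frac12}.\]

\begin{Lemma}\label{le-aux}
Let $0<\beta'<\beta<1$ and $2\le p<\infty$. The following hold, with constants depending on these exponents.

{\rm(i)} Let $f\in L^2$ and $f=c+f_1+f_2$ with $c$ constant. Then $T_0[f]=a_1+a_2$ with
\[|a_1|_{p,\beta}+\|a_2\|_2\lesssim|f_1|_{p,\beta}+\|f_2\|_2.\]

{\rm(ii)} If $(p-2)(\beta-\beta')>2+2\beta'$, then $\|(|f|-\jx^\beta)_+\|_2^2\lesssim|f|_{p,\beta'}^p$.
\end{Lemma}

\begin{proof}
(i) Take $a_2=T[f_2]$ and $a_1=T_0[c+f_1]-\ip{T[f_2]}{\psi_0}$. Let $\psi$ be a cutoff equal to $1$ on $B_{2r}$ and supported in $B_{4r}$. On $B_r$,
\[T[c+f_1]=c_r+T[\psi f_1]+\int(K(x-y)-K(-y))(1-\psi(y))f_1(y)\,dy\]
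for a constant vector $c_r$. The last two terms have $L^p(B_r)$ norm $\lesssim r^{\beta+2/p}|f_1|_{p,\beta}$, because $\beta<1$. Hence $|c_{2r}-c_r|\lesssim r^\beta|f_1|_{p,\beta}$. Summing over dyadic $r$ gives the claim.

(ii) Use $(|f|-\jx^\beta)_+^2\le|f|^p\jx^{-(p-2)\beta}$ and sum over dyadic annuli.
\end{proof}

\subsection{Building blocks}
Unstable SQG vortices with two fronts were constructed in \cite{CFMS}. We need more information: the dominant mode must be simple, have angular number two, and couple to both neighboring levels. Moreover the center must not rotate. We use polar coordinates $(r,\phi)$ and write $T[V]=\Omega(r)x^\perp$. Transposes refer to $\ip\cdot\cdot$.

\begin{Lemma}\label{le-V}
There is a smooth radial $V$, supported in $\overline B_1$ and constant near $0$, with $\Omega(0)=0$ and the following properties.

{\rm(i)} There are smooth functions $g=g_0(r)e^{2i\phi}$ and $\chi=\chi_0(r)e^{-2i\phi}$ with $\cL g=\lambda g$, $\cL^t\chi=\lambda\chi$, $\Re\lambda=1$ and $\ip g\chi=1$. The function $g$ is supported in $\overline B_1$, and $|\nabla^i\chi|\le C_i\jx^{-3-i}$ for $i\ge0$.

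{\rm(ii)} Near the origin $\chi=\zeta_0+O(|x|^4)$, where $\zeta_0$ is a multiple of $(x_1-ix_2)^2$, and $c_0:=\ip g{\zeta_0}\neq0$.

{\rm(iii)} With $Pf=\ip f\chi g+\ip f{\bar\chi}\bar g$, we have $\|e^{t\cL}(I-P)\|_{L^2\to L^2}\le Ce^{t/2}$ for $t\ge0$.
\end{Lemma}

\begin{proof}
\emph{Step 1: reduction.} Let $V$ be any smooth radial function supported in $\overline B_1$ and constant near $0$. Then $\cL=-\Omega\partial_\phi+r^{-1}V'\partial_\phi\Lambda^{-1}$. For $m\ge1$,
\[\Lambda^{-1}(fe^{im\phi})=e^{im\phi}\int K_m(r,r')f(r')r'\,dr',\]
where $K_m$ is symmetric and, for $r'<r$ and $\gamma_l=4^{-l}\binom{2l}l$,
\begin{equation}\label{Km}
K_m(r,r')=\frac1{2\pi}\int_0^{2\pi}\frac{\cos m\phi\,d\phi}{|r-r'e^{i\phi}|}=\frac1r\sum_{l\ge0}\gamma_l\gamma_{l+m}\Big(\frac{r'}r\Big)^{m+2l}.
\end{equation}
These kernels are positive and diverge logarithmically on the diagonal. The difference $K_1-K_2$ is continuous, and its value at $(1,1)$ is $\frac1{2\pi}\int_0^{2\pi}\sin\frac{3\phi}2\,d\phi=\frac2{3\pi}$.

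Put $k_m=K_m/(rr')$ and $dM=V'(r)r^2dr$. Applying $\Lambda^{-1}$ to $\partial_1V$ gives
\[\Omega(r)=\int k_1(r,r')\,dM(r'),\qquad\Omega(0)=\frac12\int r^{-3}dM.\]
On $L^2(|M|)$ define $H_m\xi=\Omega\xi-\int k_m\xi\,dM$. Then
\[\cL(V'\xi e^{im\phi})=-imV'(H_m\xi)e^{im\phi}.\]
If $\Re\lambda>0$, division by $\lambda+im\Omega$ shows that every generalized eigenfunction of $\cL$ in the mode $m$ has the form $V'\xi e^{im\phi}$. So the unstable eigenvalues in this mode are, with multiplicity, the numbers $-im\varpi$, where $\varpi$ is an eigenvalue of $H_m$ with $\Im\varpi>0$. Negative modes follow by conjugation, and $\cL=0$ on radial functions. As $H_m$ is self-adjoint up to a compact operator, its non-real spectrum consists of isolated eigenvalues.

Call $V$ \emph{good} if the following hold.
\begin{itemize}
\item $H_2$ has an algebraically simple eigenvalue $\varpi$ with $\Im\varpi>0$, whose eigenfunction $\xi$ satisfies $I_+:=\int r\xi\,dM\ne0$ and $I_-:=\int r^{-4}\xi\,dM\ne0$.
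\item The rest of the spectrum of $H_2$, and the spectrum of $H_1$, have imaginary part less than $\frac14\Im\varpi$.
\item $\sup_{m\ge3}m\|H_m-H_m^*\|<\frac12\Im\varpi$.
\end{itemize}

\emph{Step 2: one front.} Let $F(r)$ increase smoothly from $-1$ to $0$ on $[1-d,1]$ and be constant elsewhere. As $d\to0$, the measure $M_F$ tends to the unit mass at $1$. Fix $d$ so small that $\frac12\le\Omega_F(0)<1$ and, on $[1-d,1]^2$,
\[M_F(\R)\,k_1\ge2,\qquad 0<M_F(\R)(k_1-k_2)<\tfrac14.\]
The operators $H_m^F$ are self-adjoint, with essential spectrum in $[2,\infty)$. The quadratic form of $H_1^F$ is $\frac12\iint k_1|\xi(r)-\xi(r')|^2dM_FdM_F$, so its spectrum lies in $\{0\}\cup[2,\infty)$.

Testing with $\xi=1$ shows that $H_2^F$ has a lowest eigenvalue $\varpi_0<\frac14$. Since $k_2>0$, it is simple and has a positive eigenfunction $\xi_0$. Since $H_1^F\ge0$ and $k_1>k_2$, testing with $\xi_0$ gives $\varpi_0>0$.

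\emph{Step 3: inserting a small front.} Given $V$, let $V^\sharp=V+b\ell F(\cdot/\ell)$, with $b\ne0$ bounded and $\ell\to0$. Then $\Omega^\sharp(0)=\Omega(0)+b\Omega_F(0)$. We identify $L^2(|M^\sharp|)$ with $L^2(|M|)\oplus L^2(M_F)$, the second component of $\xi$ being $(|b|\ell^3)^{1/2}\xi(\ell\,\cdot)$. As $k_m$ is homogeneous of degree $-3$,
\begin{equation}\label{block}
H_m^\sharp=\begin{pmatrix}H_m+O(\ell^3)&-\operatorname{sgn}(b)B_m\\-B_m'&\Omega(0)+bH_m^F+O(\ell^2)\end{pmatrix}.
\end{equation}
The $O$ terms are multiplications by real functions independent of $m$. The operators $B_m$ and $B_m'$ integrate the kernel $(|b|\ell^3)^{1/2}k_m(r,\ell r')$ against $dM_F(r')$ and $dM(r)$ respectively. By \eqref{Km},
\begin{equation}\label{Bm}
\|B_m\|+\|B_m'\|\le C\ell^{\frac32}(C\ell)^{m-1},\qquad k_2(r,\ell r')=\tfrac38\ell r'r^{-4}+O(\ell^3).
\end{equation}
For $\xi=(\xi_1,\xi_2)$ of norm $O(1)$,
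\begin{equation}\label{Ipm}
\begin{split}
I_+^\sharp&=\int r\xi_1\,dM+O(\ell^{\frac52}),\\
I_-^\sharp&=\int r^{-4}\xi_1\,dM+\operatorname{sgn}(b)|b|^{\frac12}\ell^{-\frac52}\int r^{-4}\xi_2\,dM_F.
\end{split}
\end{equation}

\emph{Step 4: a good vortex.} Take $V=F$ and $b<0$. The diagonal blocks in \eqref{block} are then self-adjoint, and $B_m'=B_m^*$. By continuity we can choose $b=b(\ell)\to1-\Omega_F(0)/\varpi_0<-1$ so that, for $m=2$, the lowest eigenvalue of the first block equals the highest eigenvalue of the second. Call this value $\varpi_\ell$.

Let $(\xi_1,\xi_2)$ be an eigenvector of $H_m^\sharp$ with non-real eigenvalue. Pairing the two rows with $\bar\xi_1$ and $\bar\xi_2$ and taking imaginary parts gives $\|\xi_1\|=\|\xi_2\|$. Hence the eigenvalue is within $\|B_m\|$ of the spectra of both diagonal blocks. For $m=1$ this is impossible, because those spectra lie within $o(1)$ of $\{0\}\cup[2,\infty)$ and of $\{\Omega_F(0)\}\cup(-\infty,-1]$. For $m=2$ the eigenvalue must be near $\varpi_\ell$.

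The eigenvalue $\varpi_\ell$ of the diagonal part is double and uniformly isolated. By first order perturbation theory and \eqref{Bm}, it splits into two simple eigenvalues
\[\varpi_\ell\pm ic_1\ell^{\frac52}+o(\ell^{\frac52}),\qquad c_1>0,\]
with eigenvectors $(\xi_0,\pm i\xi_0)+o(1)$. By \eqref{Ipm} and $\xi_0>0$, we have $I_\pm^\sharp\ne0$. Also $\sup_{m\ge3}m\|B_m\|\le C\ell^{7/2}$. So $V^\sharp$ is good for small $\ell$.

\emph{Step 5: stopping the center.} Let $V$ be good, and fix $b\ne0$. As $\ell\to0$, the operator \eqref{block} converges in norm to a block diagonal one whose second block is self-adjoint. Together with \eqref{Bm}, this shows that the spectral conditions persist, with $\varpi^\sharp\to\varpi$, $\xi_1\to\xi$ and $I_+^\sharp\to I_+$. Solving the second row for $\xi_2$ and using \eqref{Bm} and \eqref{Ipm}, we get
\[I_-^\sharp\to I_-\Big(1+\tfrac38b\int r^{-4}\big(\Omega(0)+bH_2^F-\varpi\big)^{-1}r\,dM_F\Big).\]
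The resolvent has norm at most $1/\Im\varpi$. So there is $c_F>0$, depending only on $F$, such that $V^\sharp$ is good when $|b|\le c_F\Im\varpi$ and $\ell$ is small.

If $\Omega(0)\neq0$, choose an integer $J$ so large that $b=-\Omega(0)/(J\Omega_F(0))$ satisfies $|b|\le\frac12c_F\Im\varpi$. Make $J$ such insertions, each changing $\Im\varpi$ by less than $1/(2J)$ times its original value. The result is a good $V$ with $\Omega(0)=0$. We multiply it by a positive constant so that $\lambda=-2i\varpi$ has real part $1$.

\emph{Step 6: conclusion.} Let $g_0=V'\xi$. The identity $(\lambda+2i\Omega)g=2ir^{-1}V'\Lambda^{-1}g$ shows that $g$ is smooth. It also shows that
\[\chi=(\lambda+2i\Omega)^{-1}\Lambda^{-1}(g_0e^{-2i\phi})\]
is an eigenfunction of $\cL^t=\Omega\partial_\phi-\Lambda^{-1}r^{-1}V'\partial_\phi$. Algebraic simplicity gives $\ip g\chi\ne0$, and we normalize $\chi$. Its decay follows from \eqref{Km}. By \eqref{Km} again, the coefficient of $\zeta_0$ is a nonzero multiple of $I_-$, while $\ip g{(x_1-ix_2)^2}=2\pi I_+$. This proves (i) and (ii).

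The symmetric part of $\cL$ is the compact form $-\frac12Q(\cdot,\cdot\,;V)$. So $\cL$ is a compact perturbation of a skew-adjoint operator, and its essential growth bound is at most $0$. On the range of $I-P$, all eigenvalues have real part at most $\frac14$. Now (iii) follows from \cite[Theorem V.3.1]{EN}.
\end{proof}

We use (iii) through approximate solutions of the dual equation.

\begin{Lemma}\label{le-test}
Let $\zeta\in L^2$ and $\kappa>0$. There is a Lipschitz curve $\Phi(s)$, $s\ge0$, in a finite dimensional subspace of $C_c^\infty(\R^2\setminus\{0\})$, vanishing for large $s$, such that
\[\|\Phi(0)-(I-P^t)\zeta\|_2+\int_0^\infty e^{-\frac34s}\|\Phi'-\cL^t\Phi\|_2\,ds\le\kappa.\]
\end{Lemma}

\begin{proof}
By density we may assume $\zeta\in C_c^\infty$. The curve $e^{s\cL^t}(I-P^t)\zeta$ is $C^1$ in $L^2$, continuous in the graph norm, and $O(e^{s/2})$. Cut it off at a large time and interpolate linearly on a fine grid. Then approximate the values at the nodes, in the graph norm, by elements of $C_c^\infty(\R^2\setminus\{0\})$. This space is a core for $\cL^t$, since it is dense and invariant under the flow of $T[V]$, and $\cL^t-\Omega\partial_\phi$ is bounded.
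\end{proof}

\subsection{Estimates at one level}
Since $q(1-\alpha)>4$, we can fix $\alpha<\beta'<\beta<1$ with $(q-2)(\beta-\beta')>2+2\beta'$. In this subsection we fix $n\le N$ and $\sigma$, take $0\le t\le\bar t$, and assume
\begin{equation}\label{small}
|G(0)-c|_{q,\beta'}\le\varepsilon\ \text{ for some }c\in\R,\qquad \nu\le\varepsilon.
\end{equation}
All constants are independent of $n$, $N$, $\sigma$ and $\theta_0$. Put $e_0=\rho^{1+10/\delta}$.

\begin{Lemma}\label{le-G}
We have $|G-c|_{2,\beta}+|T_0[G]|_{2,\beta}\le e_0$.
\end{Lemma}

\begin{proof}
Constants in this proof may depend on $\rho$ and $q$. Let $A\ge2$ and
\[f=\varepsilon^{-1}e^{-At}(G-c),\qquad a=\varepsilon^{-1}e^{-At}T_0[G],\qquad Y(t)=\|(|f|-\jx^\beta)_+\|_2.\]
Lemma \ref{le-aux}(ii) gives $Y(0)\le C_1$ for some $C_1\ge1$. Since $|\nabla V^o|\lesssim\jx^{\alpha-1}$, Kato's inequality gives
\begin{equation}\label{kato}
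(D+A)(|f|-\jx^\beta)\le C(|a|+|v|)\jx^{\beta-1}-\jx^\beta.
\end{equation}

Suppose $\varepsilon e^{A\bar t}\le1$, and consider an initial time interval on which $Y\le2C_1$. Fix a large $p$. By Lemma \ref{le-aux}(i), each of $a$ and $T_0[G]$ is a sum of a function bounded in $|\cdot|_{p,\beta}$ and a function bounded in $L^2$. Gronwall's inequality for \eqref{W} then bounds $\|W\|_2$. As $|T[V+V^o]|\lesssim\jx^\alpha$, the velocity $v$ has a decomposition of the same kind. None of these bounds depends on $A$.

By Lemma \ref{le-aux}(ii) with the exponents $2\beta-1<\beta$, the positive part of the right hand side of \eqref{kato} has $L^2$ norm at most some $C_2$ independent of $A$. Thus $Y'+AY\le C_2$. With $A=C_2+2$, we obtain $Y\le C_1$ on all of $[0,\bar t]$. The quantity in the lemma is therefore at most $C\varepsilon e^{A\bar t}$, and we take $\varepsilon$ small.
\end{proof}

Let $k=\lceil10/\delta\rceil+2$. We measure the influence of the inner part by
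\[S(t)=\sup\big\{|Q(\vartheta,\vartheta;\zeta)|:\ \|\nabla^i\zeta\|_\infty\le1\text{ for }2\le i\le k\big\}+\omega^{N-n+1}+\rho^{10/\delta}.\]
Then $\nu\le e_0\le\rho S$. By \eqref{Qb} and \eqref{inner},
\begin{equation}\label{Smax}
S+|Q(\vartheta,\vartheta;\chi)|\le C\omega.
\end{equation}
For a function $f$ of time, put
\[f^*(t)=\sup_{0\le s\le t}e^{\mu(t-s)}|f(s)|,\qquad W^*=(\|W\|_2)^*,\qquad\Gamma=S^*+\rho W^*.\]
We repeatedly use $f^*(s)\le e^{-\mu(t-s)}f^*(t)$ for $s\le t$. In particular $\int_0^t(1+t-s)^if^*(s)\,ds\le C_if^*(t)$. Note also that $e^{\mu t}\|W(0)\|_2\le CS^*(t)$.

\begin{Lemma}\label{le-in}
If $\zeta$ has zero mean on every circle centered at $0$, then
\begin{equation}\label{in2}
|\ip\vartheta\zeta|\le C_\delta\Gamma\big(\|\zeta\|_{C^k(B_{2h})}+\min\{\|\zeta\|_2,\|\zeta\|_\infty\}\big).
\end{equation}
Moreover,
\begin{equation}\label{in1}
\|\vartheta\|_{(L^1\cap L^2)(|x|\ge h)}+\|T[\vartheta]\cdot\nabla(V+V^o)\|_2\le C_\delta\Gamma.
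\end{equation}
\end{Lemma}

\begin{proof}
Let $p=2k$, so that $\rho^{p/2}\le e_0$. Let $\psi$ be the $p$-th power of a radial cutoff that vanishes on $B_{h/2}$ and equals $1$ outside $B_h$. Then $|\nabla\psi|\le C_\delta\psi^{1-1/p}$, $\psi\vartheta(0)=0$, and
\[D(\psi\vartheta)=\vartheta\,(T[W]+T_0[G]+T[\vartheta])\cdot\nabla\psi-2\nu\nabla\vartheta\cdot\nabla\psi-\nu\vartheta\Delta\psi.\]
By the energy inequality for $\vartheta$, the viscous terms have $L^1_tL^2_x$ norm at most $e_0$ when $\varepsilon$ is small. The terms containing $W$ and $G$ have $L^2$ norm at most $C_\delta\rho(\|W\|_2+e_0)\le C_\delta\Gamma$. By \eqref{inner} and the inequalities of H\"older and Young,
\[\|\vartheta T[\vartheta]\cdot\nabla\psi\|_2\le C_\delta\|\psi\vartheta\|_2^{1-\frac1p}\|\vartheta\|_\infty^{\frac1p}\|T[\vartheta]\|_{2p}\le C_\delta\rho^{\frac12}\big(\|\psi\vartheta\|_2+\rho^{\frac p2}\big).\]
Since $C_\delta\rho^{1/2}\bar t\le1$, Gronwall's inequality gives $\|\psi\vartheta\|_2\le C_\delta\Gamma$. The source terms are supported in $B_h$, so the same bound holds in $L^1$. This is the first half of \eqref{in1}.

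In view of this bound, it suffices to prove \eqref{in2} for $\zeta$ supported in $B_{2h}$ with $\|\zeta\|_{C^k}\le1$. Let $\zeta(s)$ be transported by $T[V+V^o]$, with $\zeta(t)=\zeta$. Each circle is rotated rigidly. So $\zeta(s)$ has zero circular means and $\|\zeta(s)\|_{C^k}\le C_\delta(1+t-s)^k$. Therefore
\[\Big|\frac d{ds}\ip\vartheta{\zeta(s)}\Big|\le C_\delta(1+t-s)^k\big(S+\rho^2\|W\|_2+e_0\big).\]
At $s=0$ only the seed contributes to the pairing. It has zero mass and zero first moments, so its contribution is at most
\begin{equation}\label{seed}
C\omega\rho^{(4+\alpha)(N-n)}\|\nabla^2\zeta(0)\|_\infty\le CS(0)\|\nabla^2\zeta(0)\|_\infty.
\end{equation}
Integration in $s$ proves \eqref{in2}.

Finally, let $\psi_1$ be a radial cutoff equal to $1$ on $B_h$ and supported in $B_{2h}$. We already know that $\|T[(1-\psi_1)\vartheta]\|_2\le C_\delta\Gamma$. For $|x|\ge4h$, the radial component of $T[\psi_1\vartheta](x)$ is the pairing of $\vartheta$ with $\psi_1K(x-\cdot)\cdot x/|x|$. This function has zero circular means and $C^k$ norm at most $C_\delta|x|^{-2}$. The field $\nabla(V+V^o)$ is bounded, radial and zero on $B_{4h}$. So \eqref{in2} gives the second half of \eqref{in1}.
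\end{proof}

The next lemma controls the whole perturbation by its unstable amplitude. It uses no derivatives of $W$.

\begin{Lemma}\label{le-W}
There is $\eta_0>0$, depending only on $V$, such that if $z^*(t)\le\eta_0$ and $S^*(t)\le\rho^\delta$, then at time $t$
\begin{gather}
W^*\le Cz^*+C_\delta S^*,\label{W1}\\
\big|z'-\lambda z-\tfrac12Q(\vartheta,\vartheta;\chi)\big|\le C(W^*)^2+C_\delta\rho(W^*+S^*).\label{W2}
\end{gather}
In addition, for every $\zeta\in L^2$ and $\kappa>0$,
\begin{equation}\label{W3}
|\ip{W-2\Re(zg)}\zeta|\le\kappa W^*+C_{\zeta,\kappa}(W^*)^2+C_{\zeta,\kappa,\delta}\Gamma.
\end{equation}
\end{Lemma}

\begin{proof}
Assume for now that $W^*(t)\le1$. For $0\le j\le n$ write $\zeta^{[j]}=\rho^j\zeta(\rho^j\cdot)$, which has the same $L^2$ norm as $\zeta$.

\emph{Testing at each scale.} Let $\zeta$ be $\chi$ or an element of $C_c^\infty(\R^2\setminus\{0\})$. By \eqref{W},
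\begin{equation}\label{weak}
\frac d{dt}\ip W{\zeta^{[j]}}=s_j\ip W{(\cL^t\zeta)^{[j]}}+R_j,
\end{equation}
where
\[\begin{split}
R_j={}&\sum_{i\ne j}\Big(\ip W{T[V_i]\cdot\nabla\zeta^{[j]}}-\ip{T[W]\cdot\nabla V_i}{\zeta^{[j]}}\Big)\\
&+\ip W{(T[W+\vartheta]+T_0[G])\cdot\nabla\zeta^{[j]}+\nu\Delta\zeta^{[j]}}\\
&-\ip{T[\vartheta]\cdot\nabla(V+V^o)+T_0[G]\cdot\nabla V-\nu\Delta(V+V^o)}{\zeta^{[j]}}.
\end{split}\]
Because $\Omega(0)=0$, the functions $\Omega$, $\nabla V$, $\zeta$ and $|x|\nabla\zeta$ are all $O(\min\{|x|^2,|x|^{-3}\})$. So the $i$-th term in the sum is at most $C_\zeta\rho^{|i-j|}\|W\|_2$. Lemma \ref{le-G} and $\beta<1$ give $\|T_0[G]\cdot\nabla\zeta^{[j]}\|_2\le C_\zeta e_0$. Also $\|\nabla\zeta^{[j]}\|_\infty\le C_\zeta\rho^{2j}$ and $\|\Delta V_i\|_2\le Cs_i$. With \eqref{inner} and \eqref{in1}, we conclude that
\begin{equation}\label{Rj}
|R_j|\le C_\zeta\rho^{2j}\|W\|_2^2+C_{\zeta,\delta}\Gamma.
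\end{equation}

Now let $\zeta\in L^2$, and take $\Phi$ from Lemma \ref{le-test}. Differentiate $\ip{W(t-s)}{\Phi(s_js)^{[j]}}$ in $s$ using \eqref{weak}, and integrate over $[0,t]$. Since $\mu\ge\frac34s_j$, we obtain
\begin{equation}\label{stable}
\big|\ip W{((I-P^t)\zeta)^{[j]}}\big|\le\kappa W^*+C_{\zeta,\kappa}\rho^{2j}(W^*)^2+C_{\zeta,\kappa,\delta}\Gamma.
\end{equation}
By \eqref{in2}, $|z-\ip W\chi|\le C_\delta\Gamma$. So the case $j=0$ gives \eqref{W3}.

For $j\ge1$ we have $\mu-s_j\ge\delta/4$ and $\rho^{2j}(W^*)^2\le\Gamma$. Hence \eqref{weak} and \eqref{Rj} with $\zeta=\chi$ give $|\ip W{\chi^{[j]}}|\le C_\delta\Gamma$. Together with \eqref{stable},
\begin{equation}\label{outer}
|\ip W{\zeta^{[j]}}|\le\kappa W^*+C_{\zeta,\kappa,\delta}\Gamma,\qquad j\ge1.
\end{equation}

\emph{The energy estimate.} By \eqref{W} and \eqref{in1},
\[\frac d{dt}\|W\|_2^2\le\sum_{j=0}^n|Q(W,W;V_j)|+C_\delta\Gamma W^*.\]
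The form $Q(\cdot,\cdot\,;V)$ is compact. So for each $\kappa'>0$ there is a finite set $\mathcal Z\subset L^2$ such that, by scaling,
\[|Q(W,W;V_j)|\le s_j\Big(\kappa'\|W\|_2^2+\sum_{\zeta\in\mathcal Z}|\ip W{\zeta^{[j]}}|^2\Big).\]
For $j=0$, take $\kappa'=\frac1{16}$ and apply \eqref{W3} with a small $\kappa$ depending only on $V$. For $j\ge1$, take $\kappa'=\frac\delta{16}$, apply \eqref{outer} with a small $\kappa$ depending on $\delta$, and use $\sum_{j\ge1}s_j\le1/\delta$. This yields
\[\frac d{dt}\|W\|_2^2\le\tfrac12(W^*)^2+C(z^*)^2+C(W^*)^4+C_\delta\Gamma^2.\]
The right hand side at time $s\le t$ is at most $e^{-2\mu(t-s)}$ times its value at time $t$, and $2\mu\ge1$. So $(W^*)^2$ is bounded by an expression of the same form. For small $\rho$ we absorb the term $C_\delta\rho^2(W^*)^2$. Thus \eqref{W1} holds as long as $W^*\le\eta_1$, where $\eta_1\le1$ depends only on $V$.

Choose $\eta_0$ so that \eqref{W1} implies $W^*\le\eta_1/2$. We have $W^*(0)\le C\omega$, and $z^*$ and $S^*$ are nondecreasing. By continuity, $W^*\le\eta_1$ up to time $t$. This proves \eqref{W1} and justifies the assumption $W^*\le1$.

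\emph{The amplitude equation.} Testing the equation for $W+\vartheta$ with $\chi$ gives
\[z'=\lambda z+\tfrac12Q(W+\vartheta,W+\vartheta;\chi)+\ip{W+\vartheta}{\zeta^o}+O(C_\delta e_0),\]
where $\zeta^o=T[V^o]\cdot\nabla\chi+T\cdot[\chi\nabla V^o]$. This function has angular number $-2$. The decay used above gives $\|\zeta^o\|_2+\|\zeta^o\|_{C^k(B_1)}\le C_\delta\rho$. Now \eqref{W2} follows from \eqref{in2}, \eqref{inner} and the first bound in \eqref{Qb}.
\end{proof}

It remains to compute what one level passes to the next.

\begin{Lemma}\label{le-S}
Suppose $z^*(t)\le2\eta$ and $S^*(t)\le\rho^\delta$, and let $\vartheta^+=V+w+\vartheta$. If $\|\nabla^i\zeta\|_\infty\le\rho^{i-2}$ for $2\le i\le k$, then at time $t$
\begin{equation}\label{S1}
\|w\|_{L^1\cap L^2}+|Q(\vartheta^+,\vartheta^+;\zeta)|\le Cz^*+C_\delta S^*.
\end{equation}
If $|y|\le2h$, then
\begin{equation}\label{S2}
\big|\tfrac12Q\big(\vartheta^+,\vartheta^+;\rho^{-2}\chi(y+\rho\,\cdot)\big)-\lambda c_0z\big|\le Chz^*+C_\delta S^*.
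\end{equation}
\end{Lemma}

\begin{proof}
The source in \eqref{w} is supported in $\overline B_1$ and has $L^2$ norm at most $C\|W\|_2+C_\delta\Gamma$. By \eqref{W1},
\[W^*+\|w\|_{L^1\cap L^2}\le CA,\qquad A:=z^*+C_\delta S^*\le3\eta.\]
Write $\mathcal E$ for any quantity bounded by the right hand side of \eqref{S2}. Given the order in which the parameters are chosen, $hA$, $C_hA(A+\rho)$ and $C_\delta\Gamma$ are of this type.

Let $\|\nabla^2\zeta\|_\infty\le C$ and $\|\nabla^i\zeta\|_\infty\le C_\delta\rho^{i-2}$ for $2\le i\le k$. This covers both test functions in the lemma. We have $Q(V,f;\zeta)=\ip f{\tilde\zeta}$, where
\[\tilde\zeta(x)=\int K(x')\cdot\big(\nabla\zeta(x+x')-\nabla\zeta(x)\big)V(x+x')\,dx',\qquad|\tilde\zeta|\le C\jx^{-1}.\]
The function $\tilde\zeta$ has zero circular means, because $Q(V,f;\zeta)=0$ for radial $f$.

Let $\zeta_1$ be the convolution of $\zeta$ with a $C_c^\infty$ kernel of integral one whose moments of orders $1,\dots,k$ vanish. Then $\|\nabla^2(\zeta-\zeta_1)\|_\infty\le C_\delta\rho^{k-2}\le C_\delta S$ and $\|\tilde\zeta_1\|_{C^k}\le C_\delta$. So \eqref{Qb} and \eqref{in2} give $|Q(V,\vartheta;\zeta)|\le C_\delta\Gamma$. Moreover $Q(V,V;\zeta)=0$, $|Q(\vartheta,\vartheta;\zeta)|\le C_\delta S$, and $|Q(w,w+2\vartheta;\zeta)|\le CA(A+\rho)$. Hence
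\begin{equation}\label{main}
\tfrac12Q(\vartheta^+,\vartheta^+;\zeta)=\ip w{\tilde\zeta}+\mathcal E,
\end{equation}
which proves \eqref{S1}.

Now let $\zeta=\rho^{-2}\chi(y+\rho\,\cdot)$. Then $|\nabla^2(\zeta-\zeta_0)|\le C\min\{1,h+\rho|x|\}$. It follows that $\|\tilde\zeta-\tilde\zeta_0\|_4\le C(h+\rho^{1/2})\le Ch$. Choose $\psi\in C_c^\infty$, depending only on $h$ and $V$, with $\|\psi-\tilde\zeta_0\|_4\le h$. Then $\ip w{\tilde\zeta}=\ip w\psi+\mathcal E$.

For small $\rho$, the function $V^o$ is constant on a centered ball containing the support of $\psi$. So $D(W-w)=0$ on that ball, and $(W-w)(0)=0$. We transport $\psi$ by $T[V+V^o]$, as in the proof of \eqref{in2}, and find $|\ip{W-w}\psi|\le C_hA(A+\rho)$. Applying \eqref{W3} with $\kappa=h$ gives
\[\ip w{\tilde\zeta}=\ip{2\Re(zg)}{\psi}+\mathcal E=\ip{zg+\bar z\bar g}{\tilde\zeta_0}+\mathcal E.\]
Finally $\ip g{\tilde\zeta_0}=Q(V,g;\zeta_0)=\ip{\cL g}{\zeta_0}=\lambda c_0$, and likewise $\ip{\bar g}{\tilde\zeta_0}=0$. With \eqref{main}, this proves \eqref{S2}.
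\end{proof}

\subsection{Main iteration result}

\begin{Proposition}\label{prop}
Assume \eqref{small} at all levels $n_0\le n\le N$. At each such level, let $\tau_n(\sigma)$ be the first time at which $|z|=\eta$. Then $L\le\tau_n\le\bar t$, the function $\tau_n$ is continuous, and
\begin{gather}
S^*(\tau_n)\le\rho^\delta,\label{it1}\\
\big|z(t)-z(\tau_n)e^{\lambda(t-\tau_n)}\big|\le h\eta e^{\mu(t-\tau_n)},\qquad 0\le t\le\tau_n.\label{it2}
\end{gather}
The loop $\sigma\mapsto z(\tau_n(\sigma))$ has winding number one about the origin.
\end{Proposition}

\begin{proof}
We argue by downward induction on $n$. If $n=N$, put
\[t_*=0,\qquad Z_*=\omega\sigma.\]
If $n<N$, let $z_+$ be the amplitude of level $n+1$ at its time $\tau_{n+1}$, and put
\[t_*=\frac{\tau_{n+1}}{1+\delta},\qquad Z_*=\frac{\omega c_0z_+}\delta.\]
In both cases $\sigma\mapsto Z_*$ has winding number one. Its modulus $E=|Z_*|$ is independent of $\sigma$, and $\omega\le E\le C_\delta\omega$. Set $Z(t)=e^{-\lambda(t-t_*)}z(t)$ and $\Sigma=\frac12Q(\vartheta,\vartheta;\chi)$.

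\emph{Step 1: receiving the signal.} We claim that
\begin{equation}\label{step1}
\begin{gathered}
S(t)\le3\omega e^{t-t_*}\quad\text{and}\quad|Z(t)|\le2E\qquad\text{for }0\le t\le t_*,\\
|Z(t_*)-Z_*|\le E/8.
\end{gathered}
\end{equation}
For $n=N$ this is immediate, so let $n<N$ and $t\le t_*$. Put $m(t)=e^{\mu(1+\delta)(t-t_*)}$, and note that $\mu(1+\delta)\ge1+\delta/4$.

By \eqref{it1} and \eqref{it2}, level $n+1$ satisfies $z^*\le2\eta m(t)$ and $S^*\le\rho^\delta m(t)$ at its time $(1+\delta)t$. So Lemma \ref{le-S} applies there. By \eqref{link} and \eqref{S1}, the supremum in the definition of $S$ is at most $\omega m(t)$. The two constant terms in $S$ obey the same bound: $\omega^{N-n}$ is part of $S$ at level $n+1$, and $\rho^{10/\delta}\le\omega e^{-\bar t}$. This proves the bound on $S$. By \eqref{seed}, $|Z(0)|\le Ce^{t_*}S(0)\le C\omega$.

Consider the maximal initial subinterval of $[0,t_*]$ on which $|Z|\le\rho^{9/2}$. There Lemma \ref{le-W} gives $W^*+\Gamma\le C_\delta\rho^{9/2}e^{t-t_*}$.

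Next we locate the center $y(t)$ of level $n+1$. At that level, $\|w+\vartheta\|_2\le\frac12\|V\|_2$ by \eqref{S1} and \eqref{inner}. Hence at level $n$ we have $\|\vartheta\|_{L^2(B_\rho(y))}\ge\frac12\rho^2\|V\|_2$. In view of \eqref{in1}, the ball $B_\rho(y)$ must meet $B_h$. So $|y|\le2h$.

We may now combine \eqref{link} with \eqref{S2} and \eqref{it2} at level $n+1$, and obtain
\[\big|\Sigma(t)-\omega\lambda c_0z_+e^{\lambda(1+\delta)(t-t_*)}\big|\le Ch\eta\omega\,m(t).\]
By \eqref{W2},
\[\big|Z'-\delta\lambda Z_*e^{\delta\lambda(t-t_*)}\big|\le Ch\eta\omega e^{\frac\delta4(t-t_*)}+C_\delta\rho^{\frac{11}2}.\]
Since $t_*\ge L/2$ and $C_\delta\rho^{11/2}\bar t\le\omega$, integration gives
\[\big|Z(t)-Z_*e^{\delta\lambda(t-t_*)}\big|\le E\Big(\rho^{\frac\delta2}+Ch+C\frac\delta\eta\Big)\le\frac E8.\]
As $2E<\rho^{9/2}$, the subinterval is all of $[0,t_*]$, and \eqref{step1} follows. In particular $|z|<\eta$ on $[0,t_*]$.

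\emph{Step 2: amplification.} Consider the maximal subinterval of $[t_*,\bar t]$, starting at $t_*$, on which $|z|\le\eta$ and $|Z-Z_*|\le E/4$. There $z^*\le3|z|$. By \eqref{Smax} and \eqref{step1},
\[S^*\le C\omega e^{\mu(t-t_*)}\le C|z|e^{-\frac\delta2(t-t_*)}\le C\rho^{2\delta}.\]
The last inequality uses $|z|\le|z|^{\delta/2}$ and $|z|\le\rho^4e^{t-t_*}$. So Lemma \ref{le-W} applies and gives
\begin{equation}\label{Zp}
|Z'|\le|\Sigma|e^{-(t-t_*)}+E\big(C|z|+C_\delta\rho^{2\delta}\big).
\end{equation}
If $n=N$, then $\Sigma=0$. Otherwise $|\Sigma|\le C\omega\le C(\delta/\eta)E$ by \eqref{Smax}. Also $\int|z|\,dt\le2\eta$ over the subinterval. Hence
\[|Z(t)-Z(t_*)|\le E\Big(C\frac\delta\eta+C\eta+C_\delta\rho^{2\delta}L\Big)<\frac E8.\]
Thus $|Z-Z_*|<E/4$ until $|z|$ reaches $\eta$. This happens at a time $\tau_n$ with
\[\tau_n-t_*=\log\frac\eta{|Z(\tau_n)|}\in[4L,5L].\]
Such times are allowed, since $t_*+5L\le\bar t/(1+\delta)+5L<\bar t$. The bound on $S^*$ above gives \eqref{it1}.

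By \eqref{Zp}, $\frac d{dt}\log|z|\ge\frac12$ at $\tau_n$. As $z$ is jointly continuous in $(t,\sigma)$, the time $\tau_n$ is continuous in $\sigma$. We have $z(\tau_n)=e^{\lambda(\tau_n-t_*)}Z(\tau_n)$ and $|Z(\tau_n)-Z_*|<|Z_*|$. So $z(\tau_n)$ has the same winding number as $Z_*$.

The left hand side of \eqref{it2} equals $\eta e^{t-\tau_n}|Z(t)/Z(\tau_n)-1|$. For $t\ge\tau_n-2L$, the estimate \eqref{Zp} gives
\[|Z(t)/Z(\tau_n)-1|\le C\rho^2+C\eta+C_\delta\rho^{2\delta}L\le h.\]
For earlier $t$, the same quantity is at most $4$, and $e^{t-\tau_n}\le\rho^\delta e^{\mu(t-\tau_n)}$. This proves \eqref{it2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Vanishing viscosity solutions are preserved by translations and by the maps $\theta\mapsto|a|^{-1}\theta(x,t/|a|)$ and $\theta\mapsto-\theta(x_1,-x_2,t)$. So we may take $x_0=0$ and $a=1$.

By \eqref{crit} and $\theta_0\in L^q$, the ratio $r^{-\alpha-2/q}\|\theta_0-\Theta-c\|_{L^q(B_r)}$ is at most $\varepsilon$ for small $r$ and is bounded for all $r$. Since $\beta'>\alpha$, there is $n_0$ such that \eqref{small} holds whenever $n_0\le n\le N$.

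\emph{Step 1: separation at a fixed level.} Fix $n\ge n_0$ and let $N\ge n$. Let $t_0=\tau_n(\sigma_0)$ be the minimum of $\tau_n$. We claim that
\begin{equation}\label{sep}
|z(t_0;\sigma)-z(t_0;\sigma_0)|\ge\eta/2\quad\text{for some }\sigma.
\end{equation}
Otherwise the loop $z(t_0;\cdot)$ has winding number zero and modulus greater than $\eta/2$. By \eqref{it2}, this forces $\tau_n(\sigma)-t_0\le1$ for all $\sigma$. By \eqref{it2} again, $z(t;\sigma)\ne0$ for $t_0\le t\le\tau_n(\sigma)$. So the loop is homotopic in $\mathbb C\setminus\{0\}$ to $z(\tau_n)$, which has winding number one. This is a contradiction.

We now convert \eqref{sep} into a statement about $\theta$ itself. Let $d(\sigma)=X(t_0;\sigma)-X(t_0;\sigma_0)$, and let $A$ be a large constant depending only on $V$. By continuity there is $\sigma_1$ with
\[\max\Big\{\frac{|d(\sigma_1)|}{A\eta},\ \frac2\eta|z(t_0;\sigma_1)-z(t_0;\sigma_0)|\Big\}=1.\]
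Write $d=d(\sigma_1)$ and $W_i=W(t_0;\sigma_i)$. By \eqref{W1}, $\|W_i\|_2\le C_*\eta$, where $C_*$ depends only on $V$. Multiply $\chi$ by a radial cutoff to obtain $\chi_R\in C_c^\infty(B_R)$ with $\|\chi-\chi_R\|_2\le1/(20C_*)$. Here $R\ge2$ depends only on $V$, so $V^o$ is constant on $B_{R+1}$ for small $\rho$.

Use level $n$ coordinates centered at $X(t_0;\sigma_0)$. By \eqref{inner} and Lemma \ref{le-G}, the difference of the two solutions at time $t_0$ is
\[f=V(\cdot-d)-V+W_1(\cdot-d)-W_0+O(\rho^2)\quad\text{in }L^2(B_R).\]
If $|d|=A\eta$, then
\[|\ip f{\nabla V}|\ge\|\partial_1V\|_2^2A\eta-C(A\eta)^2-C\eta\ge\eta.\]
Otherwise the two amplitudes differ by $\eta/2$. Since $\ip{\nabla V}{\chi_R}=0$,
\[|\ip f{\chi_R}|\ge\frac\eta2-\frac\eta{10}-C(A\eta)^2-C\rho^2\ge\frac\eta4.\]

Return to the original variables. For every $N\ge n$ we have found two phases, a time $t_N\le(1+\delta)^{-n}\bar t$, a point $x_N$ and $\zeta\in\{\partial_1V,\partial_2V,\chi_R\}$ such that
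\begin{equation}\label{final}
\big|\ip{\theta^{N,\sigma_1}(t_N)-\theta^{N,\sigma_0}(t_N)}{\zeta(\rho^{-n}(\cdot-x_N))}\big|\ge\tfrac14\eta\rho^{n(2+\alpha)}.
\end{equation}
For fixed $n$, the $L^2$ estimate for \eqref{GX} bounds $x_N$ independently of $N$.

\emph{Step 2: passing to the limit.} The curves $\theta^{N,\sigma}$ stay in a fixed ball of $L^2$. Their pairings with any test function are uniformly Lipschitz in time. So they lie in a compact metrizable set, for the topology of weak convergence locally uniform in time.

For each $N$, the set $\mathcal C_N=\{\theta^{N,\sigma}:|\sigma|=1\}$ is compact and connected. A subsequence of these sets converges in the Hausdorff distance to a compact connected set $\mathcal C$. By \eqref{data}, every element of $\mathcal C$ is a vanishing viscosity solution with datum $\theta_0$.

Given $\tau>0$, choose $n\ge n_0$ with $(1+\delta)^{-n}\bar t\le\tau$. Along a further subsequence in \eqref{final}, $\zeta$ is fixed, $t_N\to t\le\tau$, $x_N\to x$, and both solutions converge. Hence the continuous functional
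\[\theta\mapsto\ip{\theta(t)}{\zeta(\rho^{-n}(\cdot-x))}\]
is not constant on $\mathcal C$. Since $\mathcal C$ is connected, the functional takes a continuum of values. So $\theta_0$ is branching. \qed

\subsection{Proof of Theorem \ref{thm1}}
Let $s_0=\frac12(1+\alpha_0)$ and $s_0<s<2$. Choose $\alpha$ and $s'$ with
\[\max\{\alpha_0,s-1\}<\alpha<\min\{1,2s-1\},\qquad\tfrac12(1+\alpha)<s'<\min\{1,s\},\]
and put $q=2/(1-s')$. Then $q>4/(1-\alpha)$, $s'>\alpha$ and $H^s\subset H^{s'}\subset L^2\cap L^q$. Take $\Theta\in H^s$ and $\varepsilon$ from Theorem \ref{thm2}.

For $l\in\mathbb N$, let $\mathcal N_l$ be the set of $\theta_0\in H^s$ for which there are $|x_0|\le1$ and $|c|\le l$ with
\[\|\theta_0-c-\Theta(\cdot-x_0)\|_{L^q(B_r(x_0))}\le\tfrac12\varepsilon r^{\alpha+\frac2q}\qquad\text{for all }r\le1/l.\]
Each $\mathcal N_l$ is closed. So $\mathcal N=\bigcup_l\mathcal N_l$ is a Borel set, and it consists of branching data by Theorem \ref{thm2}.

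Let $f\in H^s$. The function $F(x)=\int|f(x)-f(y)|^2|x-y|^{-2-2s'}dy$ is integrable. So for almost every $x_0$ we have $\int_{B_r(x_0)}F=O(r^2)$. Let $f_r$ be the mean of $f$ over $B_r(x_0)$. The fractional Sobolev--Poincar\'e inequality gives
\[\|f-f_r\|_{L^q(B_r(x_0))}=O(r)=O(r^{s'+\frac2q}).\]
Summing over dyadic radii, we see that $f_r$ converges to some $c$, and
\[\|f-c\|_{L^q(B_r(x_0))}=O(r^{s'+\frac2q})=o(r^{\alpha+\frac2q}).\]
Therefore $f+\Theta(\cdot-x_0)\in\mathcal N$ for almost every $x_0\in B_1$.

Let $x_0$ be uniformly distributed in $B_1$. The law of $\Theta(\cdot-x_0)$ is a compactly supported probability measure on $H^s$. We have shown that it gives full measure to $\mathcal N-f$ for every $f\in H^s$. Hence $\mathcal N$ is prevalent. \qed

\end{document}
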